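\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{cor}[thrm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thrm]{Definition}
\theoremstyle{remark}
\newtheorem{rmrk}[thrm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\He}{\mathbb H}
\newcommand{\p}{\partial}
\newcommand{\e}{\epsilon}
\newcommand{\nz}{\nabla_0}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\step}[1]{\medskip\noindent{\bf #1.}}

\begin{document}

\title[Optimal regularity at characteristic points]{Optimal regularity at characteristic points for mean convex flows in the Heisenberg group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{mean curvature flow, arrival time, Heisenberg group, characteristic points}

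\begin{abstract}
We study the arrival time of the mean convex horizontal mean curvature flow in the first Heisenberg group. We prove that every Lipschitz viscosity solution is noncollapsed and of class $C^1$, that its horizontal gradient is Lipschitz, and that its characteristic points form curves. This is optimal. The blow-up at a characteristic point is a paraboloid if the point moves fast, but at slower points it can be a spiral and can fail to be unique.
\end{abstract}
\maketitle

\section{Introduction}

A mean convex hypersurface of $\R^n$ that moves by mean curvature passes each point only once. The flow is then described by one function, the arrival time, which is a viscosity solution of a degenerate elliptic equation \cite{ES}, \cite{CGG}. This function is much more regular than its equation suggests. By the work of White \cite{W1}, \cite{W2} and the noncollapsing estimate of Andrews \cite{An}, the evolving sets have controlled geometry at the scale of their curvature. Colding and Minicozzi \cite{CM} proved that the arrival time is twice differentiable everywhere, with bounded Hessian.

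In sub-Riemannian geometry a surface has a second kind of degeneracy. At a \emph{characteristic point} its tangent plane is horizontal, and the horizontal normal and the horizontal mean curvature are undefined. Capogna and Citti \cite{CC} introduced the level set flow in Carnot groups and singled out these points as the main obstacle to the theory. They cannot be avoided: in the Heisenberg group $\He$ every smooth sphere has them.

Later work has provided stochastic and variational constructions \cite{DDR}, \cite{CNP}, uniqueness results \cite{FLM}, \cite{BaC}, and regularity for graphs without characteristic points \cite{CCM}. The paper closest to ours is that of Bombardieri, Fogagnolo and Franceschi \cite{BFF}. They study the arrival time equation in $\He$,
\begin{equation}\label{AT}
-|\nz u|\operatorname{div}\Big(\frac{\nz u}{|\nz u|}\Big)=1,
\end{equation}
where $\nz$ is the horizontal gradient. They construct solutions that are Lipschitz for the right invariant distance. Assuming that the level sets form a generalized $C^2$ foliation, they also show that the curvature is unbounded near characteristic points. To our knowledge the actual regularity of solutions at these points has not been determined.

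We determine it here, with no symmetry assumption. Let $u$ be a viscosity solution of \eqref{AT} that is locally Lipschitz for the sub-Riemannian distance $d$. Let $T$ be the vertical vector field and $\Gamma=\{\nz u=0\}$.
\begin{itemize}
\item The flow is noncollapsed: on the horizontal plane through a point $p\in\Gamma$, the difference $u(p)-u$ is comparable to $d(p,\cdot)^2$ (Theorem \ref{noncoll}).
\item The function $u$ is $C^1$ in the Euclidean sense, and $\nz u$ is locally Lipschitz for $d$. The set $\Gamma$ is a one-dimensional topological manifold. Outside $\Gamma$ the solution is smooth, and near $\Gamma$ the curvature of the level sets is comparable to $1/d(\cdot,\Gamma)$ (Theorem \ref{main}).
\item Every blow-up at $p\in\Gamma$ is invariant under vertical translations, up to a shift in time. If $|Tu(p)|$ is small, that is, if the characteristic point moves fast, then $u$ has a second order expansion at $p$ (Theorem \ref{round}).
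\item For slower points this is false. There are solutions whose blow-ups at a characteristic point form a circle of distinct spirals (Theorem \ref{spiral}).
\end{itemize}
So the Euclidean bound on the Hessian survives, while twice differentiability and uniqueness of tangent flows do not. The positive results apply to the flow of every bounded strictly mean convex domain, for all positive times (Corollary \ref{global}).

We do not treat other groups, or solutions that are merely continuous. The spirals are entire solutions, and we do not prove that they arise from smooth closed initial surfaces.

\medskip

The paper is organized as follows. Section 2 fixes the notation. In Section 3 we prove a two-point inequality, and we observe that contact flows (see \cite{KR}) are approximate symmetries of \eqref{AT}. A first consequence is that Lipschitz solutions are Lipschitz in the vertical direction.

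In Section 4 we construct barriers. They show that $u$ is strictly quasiconcave along horizontal lines; for the relation between curvature and horizontal quasiconvexity see \cite{KLZZ}. Lemma \ref{segment} is modelled on the game of Kohn and Serfaty \cite{KS}.

Section 5 contains the noncollapsing estimate. No monotonicity formula is available, and we use convex geometry and an anisotropic blow-up instead. In Section 6 we prove smoothness outside $\Gamma$ by improvement of flatness, in the spirit of Savin \cite{Sa}.

In Section 7 we prove that $Tu$ is continuous across $\Gamma$. The difficulty is that the linearized equation is singular on $\Gamma$, and an extremum of $Tu$ might be carried along $\Gamma$ without reaching a smooth point. The two-point inequality excludes this. Section 8 treats blow-ups, spirals and bounded domains.

\section{Definitions and preliminary results}

\subsection{The Heisenberg group}
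Points of $\He$ are written $p=(\xi,z)$, with $\xi=(x,y)$, and
$$(\xi,z)(\xi',z')=(\xi+\xi',\,z+z'+\tfrac12\xi\wedge\xi').$$
Put $X=\p_x-\frac y2\p_z$, $Y=\p_y+\frac x2\p_z$, $T=\p_z$, $\nz=(X,Y)$, and $X_e=e_1X+e_2Y$ for $e\in\R^2$. We write $p\xi$ for $p\cdot(\xi,0)$, and $H_p=\{p\xi:\xi\in\R^2\}$. The horizontal line $s\mapsto p(se)$ is a Euclidean line, and $X_e^2\phi(p)$ is the second derivative of $\phi$ along it.

The dilations are $\delta_r(\xi,z)=(r\xi,r^2z)$. We use the gauge $|p|=(|\xi|^4+16z^2)^{1/4}$ and the distance $d(p,q)=|p^{-1}q|$, which is equivalent to the Carnot--Carath\'eodory distance. Gauge balls and planar discs centered at the origin are denoted by $B_r$ and $D_r$.

We also use the coordinate $\zeta=z-xy/2$, and then write points as $[x,y,\zeta]$. In these coordinates $X=\p_x-y\p_\zeta$, $Y=\p_y$, and
\begin{equation}\label{hess}
X_e^2\phi=D^2\phi(\hat e,\hat e)-e_1e_2\phi_\zeta,\qquad \hat e=(e_1,e_2,-ye_1).
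\end{equation}

\subsection{Weak solutions}
Where $\nz u\ne0$, equation \eqref{AT} says that $X_e^2u=-1$ for the unit vectors $e\perp\nz u$. We follow \cite{CC} and \cite{BFF}.

\begin{dfn}
Let $\mu>0$. An upper semicontinuous function $u$ is a \emph{$\mu$-subsolution} if, whenever $\phi\in C^2$ touches $u$ from above, we have
$$X^2\phi+Y^2\phi-X_n^2\phi\ge-\mu$$
at the contact point. Here $n=\nz\phi/|\nz\phi|$ if $\nz\phi\neq0$, and otherwise $n$ is some vector with $|n|\le1$. We define $\mu$-supersolutions symmetrically, and omit $\mu$ when $\mu=1$. A \emph{solution} is a continuous sub- and supersolution.
\end{dfn}

At a contact point with $\nz\phi=0$, the definition gives a unit vector $e$ with $X_e^2\phi\ge-\mu$ for subsolutions, and one with $X_e^2\phi\le-\mu/2$ for supersolutions.

Solutions are preserved by locally uniform limits, left translations, rotations about the $z$-axis, the reflection $(x,y,z)\mapsto(x,-y,-z)$, and the rescalings
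$$u_{p,r}=r^{-2}\big(u(p\,\delta_r\,\cdot)-u(p)\big).$$
A \emph{frame at $p$} is obtained by translating $p$ to the origin and rotating. In a given frame we set
$$F(\xi)=u(\xi,0),\qquad f(x,y)=u[x,y,0].$$

\subsection{Moving graphs}
If $u$ is a solution, then $u(p)-t$ solves the level set equation of \cite{CC}. That equation is geometric, so the indicator functions of the closed space-time sets $\{u\ge t\}$ and $\{u\le t\}$ are subsolutions of it \cite{Gi}. We use this as follows.

Let $0<a\le1\le K$, $\bar y=y/a$ and $\bar\zeta=\zeta/(Ka)$. Suppose that one of these two sets touches a smooth graph $\bar y=\psi(x,\bar\zeta,t)$, and lies locally below it up to the time of contact. Then $\psi_t\le E^2\psi/(1+a^2(E\psi)^2)$ at the contact point, where $E=\p_x-K^{-1}\psi\p_{\bar\zeta}$. If $|\psi|\le2$ there, it follows that
\begin{equation}\label{graph}
\psi_t-\psi_{xx}\le C(a+K^{-1})(1+|D\psi|)^2(1+|D^2\psi|).
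\end{equation}
If the set lies above the graph, the same bound holds for $\psi_{xx}-\psi_t$.

\section{Comparison and contact flows}

For two points $p,q$ we write $p^{-1}q=(\eta,\tau)$.

\begin{lemma}\label{two}
Let $u_1$ be a bounded $\mu_1$-subsolution, $u_2$ a bounded $\mu_2$-supersolution, and $k_0,A>0$. Suppose that the maximum of
$$u_1(q)-u_2(p)-\frac{k_0}2|\eta|^2-\frac{\tau^2}{2A}$$
over a compact set of pairs $(p,q)$ is attained only at interior points. Then at some maximum point
\begin{equation}\label{twoineq}
\mu_2-\mu_1\sigma^2\le k_0(1-\sigma)^2+|\eta|^2/A\qquad\text{for all }\sigma\in[0,1].
\end{equation}
\end{lemma}

\begin{proof}
Given $\delta>0$, choose a smooth nondecreasing $k(r)$ with $k=0$ near $0$, $k=k_0$ for $r\ge\delta$, and $rk'\le\delta$. Replace the penalization by
$$\psi=\int_0^{|\eta|}sk(s)\,ds+\frac{\tau^2}{2A}.$$
As $\delta\to0$ this converges uniformly to the original one, so the new maximum points are interior. At such a point rotate so that $\eta=(r,0)$, and put $w=\tau/A$. The horizontal gradients of the test functions for $u_1$ and $u_2$ are $r(k,w/2)$ and $r(k,-w/2)$.

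If they vanish, then $k=k'=0$. Testing $u_2$ alone gives $\mu_2/2\le r^2/(4A)$, which implies \eqref{twoineq}.

Otherwise let $(k,w/2)$ have direction $(\cos\beta,\sin\beta)$. The vectors $e_q=\sigma(-\sin\beta,\cos\beta)$ and $e_p=(\sin\beta,\cos\beta)$ are orthogonal to the two gradients. Along the lines $p(se_p)$, $q(se_q)$ we have
$$\eta(s)=\eta+s(e_q-e_p),\qquad \tau(s)=\tau+\tfrac s2\,\eta\wedge(e_p+e_q)-\tfrac{s^2}2\,e_p\wedge e_q .$$
Since $w\cos\beta=2k\sin\beta$, the second derivative of $\psi$ at $s=0$ is
$$k(1-\sigma)^2+(1+\sigma)^2\Big(rk'\sin^2\beta+\frac{r^2}{4A}\cos^2\beta\Big).$$
By the theorem on sums \cite[Theorem 3.2]{CIL}, this is at least $\mu_2-\mu_1\sigma^2$. Let $\delta\to0$.
\end{proof}

We need the following form of comparison as a tool. For earlier comparison results see \cite{CC}, \cite{FLM} and \cite{BaC}.

\begin{cor}\label{comp}
Let $\Omega$ be bounded. Let $u_1$ and $u_2$ be a bounded subsolution and supersolution, semicontinuous on $\overline\Omega$. If $u_1\le u_2$ on $\p\Omega$, then $u_1\le u_2$ in $\Omega$.
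\end{cor}

\begin{proof}
Otherwise, for small $\e$, the maximum of $(1-\e)u_1-u_2$ exceeds its boundary maximum. For small $A$ and all $k_0\ge1/A$, Lemma \ref{two} applies to $(1-\e)u_1$ and $u_2$, and gives $\e\le|\eta|^2/A$. But $\eta\to0$ as $k_0\to\infty$.
\end{proof}

For a smooth function $\chi$, let $\Psi_h$ be the flow of
$$\cK_\chi=\chi T+(Y\chi)X-(X\chi)Y.$$
It preserves the horizontal distribution, and it consists of vertical translations if $\chi$ is constant.

\begin{lemma}\label{contact}
Let $u$ be a solution that is $L$-Lipschitz along horizontal lines. On compact sets and for small $h$, the function $u\circ\Psi_h$ is a $\mu$-subsolution with $\mu=1+C(1+L)|h|\,\|D\chi\|_{C^3}$.
\end{lemma}

\begin{proof}
Put $\theta=|h|\,\|D\chi\|_{C^3}$. Let $\phi$ touch $u\circ\Psi_h$ from above, so that $\tilde\phi=\phi\circ\Psi_{-h}$ touches $u$. There is a unit vector $e'\perp\nz\tilde\phi$ with $X_{e'}^2\tilde\phi\ge-1$. The map $\Psi_{-h}$ sends the line of direction $e'$ to a horizontal curve. Its velocity $e$ satisfies $e\perp\nz\phi$ and $|e|=1+O(\theta)$, and its acceleration in the frame $X,Y$ is $O(\theta)$. Hence $X_e^2\phi\ge-1-C\theta|\nz\phi|$, and $|\nz\phi|\le CL$.
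\end{proof}

\begin{prop}\label{vert}
A solution that is locally Lipschitz for $d$ is locally Lipschitz in $z$.
\end{prop}

\begin{proof}
Let $\chi$ have compact support in a ball and equal $1$ on a smaller ball. We may assume $u\ge0$ on the larger ball. Near its boundary $u\circ\Psi_h=u$. Lemma \ref{contact} and Corollary \ref{comp} give $u\circ\Psi_h\le(1+C|h|)u$.
\end{proof}

\section{Construction of barriers}

From now on all solutions are $\Lambda$-Lipschitz in $z$, with $\Lambda\ge1$. This condition is invariant under rescaling, and it gives $|F-f|\le\Lambda|xy|/2$. Constants may depend on $\Lambda$. In statements at unit scale the solution is defined on a sufficiently large ball; we apply them after rescaling.

\subsection{Thin rectangles}

\begin{lemma}\label{strip}
There are $\vartheta,c>0$ with the following property. Let $0<a\le b$, and let $m$ be the minimum of $f$ on $\{\pm b\}\times[\vartheta^2a,a]$. Then
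$$f(x,\vartheta a)\ge m+c\,\frac ab(b^2-x^2)-4\Lambda^2a^2\qquad\text{for }|x|\le b.$$
\end{lemma}

\begin{proof}
Put $\e=1/(64\Lambda^2)$, $\vartheta=e^{-\pi/(2\e)}$ and $c=\vartheta^2/16$. On $(\vartheta^2a,a)$ define
$$k(y)=\tan\big(\e\log(y/\vartheta a)\big),\qquad g'=-yk,\qquad g(\vartheta a)=0.$$
Then $g\le0$, and $g\to-\infty$ at both ends. The function $\psi(x)=ca(b^2-x^2)/b$ satisfies $|\psi'|\le y/8$ and $|\psi''|\le1/8$.

Let $\phi=g+\psi-\zeta^2/(16a^2)$, and minimize $u-\phi$ over $|x|\le b$, $\vartheta^2a<y<a$, $|\zeta|\le9\Lambda a^2$. At the minimum $w=\phi_\zeta$ satisfies $|w|\le\Lambda$, so the point is interior in $\zeta$. Put $\tilde w=w-\psi'/y$. If $e\perp\nz\phi$ is a unit vector, then $ke_2=-\tilde we_1$, and \eqref{hess} gives
$$X_e^2\phi=\psi''e_1^2+(\tilde w-w)e_1e_2-\e(e_2^2+\tilde w^2e_1^2)-\frac{y^2e_1^2}{8a^2}\ge-\frac38 .$$
So the minimum lies on $x=\pm b$. There $u-\phi\ge m-4\Lambda^2a^2$.
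\end{proof}

Letting $a\to0$, we see that $u$ is \emph{quasiconcave} on horizontal segments: its minimum on a segment is attained at an endpoint. The horizontal segment that starts at $(\xi_1,0)$ and projects onto $[\xi_1,\xi_2]$ has height at most $|\xi_1\wedge\xi_2|/2$. Therefore
\begin{equation}\label{conv}
F\ge\min\{F(\xi_1),F(\xi_2)\}-\Lambda|\xi_1\wedge\xi_2|\qquad\text{on }[\xi_1,\xi_2].
\end{equation}

\begin{lemma}\label{facet}
Let $u_k$ be solutions, $m_k\downarrow0$, and
$$U_k(x,y,\zeta)=m_k^{-1}u_k[x,m_ky,m_k\zeta].$$
Let $I$ be an open interval. If the functions $U_k(\cdot,\cdot,0)$ are locally uniformly bounded below in $I\times(0,\infty)$, then they tend to $+\infty$ locally uniformly there.
\end{lemma}

\begin{proof}
The $U_k$ are $\Lambda$-Lipschitz in $\zeta$. Let $U>-\infty$ be their lower relaxed limit. Suppose that $\phi$ touches $U$ strictly from below at a point where $\phi_y\ne0$. Along a subsequence, $\phi_k=m_k\phi(x,y/m_k,\zeta/m_k)$ touches $u_k$ from below, up to a constant, at nearby points. A unit vector $e\perp\nz\phi_k$ has $e_2=O(m_k)$, so $X_e^2\phi_k=O(m_k)$. This contradicts $X_e^2\phi_k\le-1$.

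Thus $\phi_y=0$ for all test functions from below, and $U$ does not depend on $y$. Apply Lemma \ref{strip} to $u_k$, on a rectangle centered at $x\in I$ with width $m_ka$. In the limit,
$$U(x,\cdot,0)\ge\min_\pm U(x\pm b,\cdot,0)+cab .$$
Since $a$ is arbitrary, $U=+\infty$.
\end{proof}

\subsection{Flat barriers}

\begin{lemma}\label{segment}
For every $p$ and $b$ there is a unit vector $e$ such that $u(p(se))\ge u(p)-C_1b^2$ for $|s|\le b$.
\end{lemma}

\begin{proof}
By scaling, it suffices to find a centered segment of some fixed length on which $u\ge u(p)-C$. Let $p=0$ and $u(0)=0$. Let $S$ be the convex hull of $\overline D_6\cap\{F\ge-81\}$. By \eqref{conv}, $F\ge-C$ on $S$. Let $a$ be the distance from $0$ to $\p S$, and rotate so that $S\subset\{y\le a\}$. If $a$ is not small we are done. If it is small, we claim that $(\pm1,0)\in S$.

Suppose $(1,0)\notin S$. Since $\overline D_a\subset S$, the set $S$ misses $\{3\}\times[-2a,2a]$. Use the variables of \eqref{graph} in the region
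$$-4\le x\le3,\qquad|\bar y|\le2,\qquad|\bar\zeta|\le2,\qquad-80\le t\le0 .$$
If $Ka$ is small, the part of $\{u\ge t\}$ in this region projects into $S$. So it lies in $\{\bar y\le1\}$ and misses $x=3$. The function
$$\psi=-\frac{x+1}2+\frac{25-x^2}{100}e^{-t/20}+\bar\zeta^2$$
satisfies $\psi>-2$ and $\psi_t-\psi_{xx}\ge3/400$. It exceeds $1$ on the faces $x=-4$, $t=-80$ and $|\bar\zeta|=2$, while $\psi(0,0,0)<0$. Hence $\{u\ge t\}$ has a first contact with the graph of $\psi$, away from the lateral boundary. This contradicts \eqref{graph} if $K$ is large and then $a$ is small. The point $(-1,0)$ is treated by reflection.
\end{proof}

\begin{lemma}\label{side}
For each $M$ there are $\vartheta,C>0$ with the following property. Suppose $a\le\vartheta$, $f\ge0$ on $[-1,1]\times\{0\}$, and $f\ge-M$ on $[-1,1]\times[0,a]$. Then $f\ge-Ca$ on $[-\frac12,\frac12]\times[0,\vartheta a]$.
\end{lemma}

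\begin{proof}
Consider the region $|x|\le\pi/4$, $0\le\bar y\le1$, $|\bar\zeta|\le1$, $-M-1\le t\le-2\Lambda Ka$. If $Ka$ is small, the set $\{u\le t\}$ misses the faces $\bar y=0$ and $t=-M-1$. Put $s=t+M+1$ and
$$\psi=\tfrac12e^{-4s}\cos2x-\e s-\bar\zeta^2 .$$
Then $\psi_t-\psi_{xx}=-\e$, $\psi<1$, and $\psi\le0$ on the faces $|x|=\pi/4$ and $|\bar\zeta|=1$. Fix $\e$ so small that $\psi$ has a positive lower bound for $|x|\le\frac12$, $\bar\zeta=0$. For $K$ large and $a$ small, \eqref{graph} shows that $\{u\le t\}$ stays above the graph of $\psi$.
\end{proof}

\begin{cor}\label{strict}
{\rm(i)} For each $M$ there is $c>0$ such that, if $f\ge0$ on $[-1,1]\times\{0\}$ and $u\ge-M$ on $B_2$, then $u\ge c$ on $B_c$.

{\rm(ii)} Uniformly bounded solutions are locally uniformly H\"older continuous.
\end{cor}

\begin{proof}
(i) By Lemma \ref{side} and reflection, $f\ge-C|y|$ for $|x|\le\frac12$ and small $|y|$. By Lemma \ref{facet}, arguing by contradiction, there is $m=m(M)>0$ with $f(x,\pm m)\ge m$ for $|x|\le\frac14$. Quasiconcavity in the direction $Y$ gives $f\ge m$ for $|x|\le\frac14$, $|y|\le m$. Now use the Lipschitz bound in $z$.

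(ii) Let $u(0)=0$, and suppose $F\ge-M$ on $D_a$ with $a$ small. Choose the frame so that the segment of Lemma \ref{segment}, with $b=2$, lies on the $x$-axis. By \eqref{conv}, $f\ge-M-4C_1-1$ on $[-1,1]\times[-\frac a2,\frac a2]$. Lemma \ref{side} gives $F\ge-5C_1$ on $D_{\vartheta a/2}$. Rescale by the factor $\frac12$ and repeat with $M=20C_1$. This gives $F(\xi)\ge-C|\xi|^\alpha$ for some $\alpha>0$. The same holds at every point, which proves (ii).
\end{proof}

By (i), $u$ is not constant on any horizontal segment. It is therefore \emph{strictly unimodal} on each such segment: it first increases strictly and then decreases strictly, and either part may be absent. Define
$$\Gamma=\Gamma(u)=\{p:\ u(p\xi)\le u(p)\text{ for all small }\xi\}.$$
We shall see that $\Gamma=\{\nz u=0\}$. From a point of $\Gamma$, the function $u$ decreases strictly along each horizontal ray, as long as the ray stays in the domain. So $\Gamma$ is relatively closed, and it meets each horizontal segment at most once. In particular it has measure zero.

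\section{Noncollapsing}

Let $F_k$ be functions on expanding subsets of the plane that satisfy \eqref{conv}, with $F_k(0)=0$. Along a subsequence, the hypographs of $\min\{F_k,0\}$ converge in the sense of Kuratowski to the hypograph of a function $F_\infty$. We call $\cC=\{F_\infty>-\infty\}$ the \emph{limit domain}. By \eqref{conv} it is convex, and the $F_k$ are locally uniformly bounded below in its interior. Outside $\overline\cC$ they tend to $-\infty$ locally uniformly.

\begin{thrm}\label{noncoll}
There are $c_0,C_0>0$, depending only on $\Lambda$, such that for each solution $u$ and each compact set $\Gamma'\subset\Gamma$ there is $r>0$ with
\begin{equation}\label{N}
c_0|\xi|^2\le u(p)-u(p\xi)\le C_0|\xi|^2\qquad\text{for }p\in\Gamma',\ |\xi|\le r.
\end{equation}
\end{thrm}

\begin{proof}
We normalize $p=0$ and $u(0)=0$.

\step1 We claim that there are $c_0$ and $R$ with this property: if $m\le c_0$ and $F\le-m|\xi|^2$ for $1\le|\xi|\le R$, then $F\le-2m$ on the unit circle.

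The claim implies the first inequality in \eqref{N}. Indeed, by compactness and strict unimodality its hypothesis holds at some small scale, with some $m>0$, for all $p\in\Gamma'$. By continuity in the radius it persists at all smaller scales, and there $m$ improves to $2m$. After finitely many repetitions we reach $c_0$.

If the claim fails, there are solutions $u_k$, $m_k\to0$ and $R_k\to\infty$ that satisfy its hypothesis, with $F_k(1,0)>-2m_k$. The functions
$$\tilde F_k(x,y)=m_k^{-1}F_k(x,m_ky)$$
satisfy \eqref{conv} with the same $\Lambda$. On compact sets and for large $k$, we have $\tilde F_k\le0$, and $\tilde F_k\le-x^2$ where $|x|\ge1$. Their limit domain $\cC$ contains $[0,1]\times\{0\}$.

\step2 We show that neither of the sets $\cC\cap\{\pm x\ge0\}$ is contained in a strip $|y-sx|<a$. Rotating the original frames by $\arctan(m_ks)$, we may assume $s=0$.

Fix $\beta>1$ and put $a_k=m_ka$. We walk from the origin in the rectangle $0\le\pm x\le\beta$, $|y|\le a_k$. At the point $[x,y,0]$ take the segment of Lemma \ref{segment} with $b=4a_k$. Follow it in a direction in which $\pm x$ does not decrease, stopping if $|y|=a_k$ or $|x|=\beta$. Then return vertically to $\zeta=0$. Each step lowers $u_k$ by at most $Ca_k^2$. Unless we stop, it advances $\pm x$ by at least $3a_k$. So we stop at a point where $f_k\ge-Ca_k(\beta+a_k)$.

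In the limit we get a point with $F_\infty\ge-Ca\beta$, and with $|y|=a$ or $|x|=\beta$. The second case gives $\beta^2\le Ca\beta$, which is false for large $\beta$.

\step3 Suppose that the recession cone of $\overline\cC$ contains no nonzero vertical vector. Then either it is a line, and $\cC$ lies in a strip, or one of the sets $\cC\cap\{\pm x\ge0\}$ is bounded. Step 2 excludes both cases. So, up to reflection, the interior of $\cC$ contains $(0,1)\times(0,\infty)$. Lemma \ref{facet} now gives $\tilde F_k\to+\infty$ there, which contradicts $\tilde F_k\le0$.

\step4 Suppose that the second inequality in \eqref{N} fails for every $C_0$, at arbitrarily small scales. After rescaling, we obtain solutions with $F_k\le-c_0|\xi|^2$ on expanding discs, and points $\xi_k\to0$ with $F_k(\xi_k)\to-\infty$. Then $0$ is not interior to their limit domain $\cC$, and we may assume $\cC\subset\{y\le0\}$.

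Let $(x,0)\in\cC$. Apply Lemma \ref{segment} at points converging to $(x,0)$ along which $F_k\to F_\infty(x,0)$. The limit segment lies in $\cC$ and is centered at $(x,0)$, so it lies on the $x$-axis. Hence the heights of the approximating segments tend to zero, and
$$F_\infty(x+b,0)\ge F_\infty(x,0)-C_1b^2 .$$
Taking $n$ steps of length $1/n$ from the origin, we get $F_\infty(1,0)\ge-C_1/n$ for every $n$. This contradicts $F_\infty(1,0)\le-c_0$.
\end{proof}

\section{Smoothness outside the characteristic set}

\begin{prop}\label{smooth}
If $p\notin\Gamma(u)$, then $u$ is $C^\infty$ near $p$ and $\nz u(p)\neq0$. If solutions $u_k$ converge to $u$ locally uniformly, then near $p$ they converge in $C^\infty$.
\end{prop}

The proof uses a linear approximation lemma. Let
$$L_\kappa=\p_t-\p_x^2-\kappa x\p_\zeta .$$
For $\kappa>0$ this is Kolmogorov's operator, which is hypoelliptic \cite{Ho}.

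\begin{lemma}\label{approx}
Let $0\le\kappa\le M$ and $0<\eta<1$. On a fixed cube of $\R^3$ let $\varphi$ be smooth with $\|\varphi\|_{C^1}\le M$, and let $g$ be continuous with
$$|g|\le M,\qquad|g(P)-g(P')|\le M(|P-P'|+\eta)^{1/3}.$$
Suppose that every $\psi$ touching $g$ from above (from below) at a point where $|D\psi|\le\eta^{-1/4}$ satisfies there
$$\pm(L_\kappa\psi-\varphi)\le M\eta^{1/2}(1+|D^2\psi|),$$
with the upper (lower) sign. Then on any smaller cube there is a solution of $L_\kappa h=\varphi$ with $|g-h|\le C\eta^\alpha$. Here $\alpha>0$ is an absolute constant.
\end{lemma}

\begin{proof}
We may assume that $\eta$ is small. Put $\e=\eta^{1/4}$ and
$$g^\e(P)=\max_{P'}\big(g(P')-|P-P'|^2/(2\e)\big).$$
At the maximum, $|P-P'|\le C\e^{1/2}$ and hence $|P-P'|^2/\e\le C\e^{1/6}$. So $0\le g^\e-g\le C\e^{1/6}$ and $|Dg^\e|\le C\e^{-1/2}$. At points of twice differentiability,
$$L_\kappa g^\e-\varphi\le C\e^{1/6}+M\e^2|D^2g^\e| .$$
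By semiconvexity, $D^2g^\e$ is a measure of local mass at most $C/\e$, with nonnegative singular part. Thus $\langle L_\kappa g-\varphi,\rho\rangle\le C\e^{1/6}\|\rho\|_{C^2}$ for test functions $\rho\ge0$. The inf-convolution gives the opposite bound.

Let $g_\sigma$ be the mollification of $g$ at scale $\sigma=\e^{1/32}$. By the modulus of continuity, $g_\sigma-g$ is $O(\sigma^{1/3})$, and so is the commutator of the mollifier with $x\p_\zeta$ applied to $g$. Hence
$$|L_\kappa g_\sigma-\varphi|\le C\e^{1/6}\sigma^{-5}+C\sigma^{1/3}\le C\sigma^{1/3}.$$
Subtract from $g_\sigma$ the solution of the Cauchy problem with zero initial datum and a cut-off of this error as source. By the maximum principle that solution is $O(\sigma^{1/3})$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{smooth}]
Let $p=0$, $u(0)=0$ and $u_r=u_{0,r}$. We call a solution \emph{$a$-flat} if, in some frame at $0$, there is a continuous function $\phi(x,t)$ on $[-1,1]^2$, decreasing in $t$, with $|\phi|\le2$ and $f(x,a\phi(x,t))=t$. Let $a(r)$ be the infimum of the $a$ for which $u_r$ is $a$-flat.

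\step1 \emph{We have $\liminf_{r\to0}a(r)=0$.} Let $A$ be the set of unit vectors $e$ such that $F(se)>0$ for some small $s>0$. It is open and nonempty, and by quasiconcavity it is disjoint from $-A$. Let $\cC$ be the limit domain of a sequence $F_{r_k}$ with $r_k\to0$. It contains the open cone over $A$.

Suppose that $se_0$ is interior to $\cC$, with $e_0\in\p A$ and $s>0$. For $e\in A$ close to $e_0$ and large $k$, the function $u_{r_k}$ is nonnegative on a horizontal segment centered at $(se,0)$. By Corollary \ref{strict}(i) it is positive on a ball about that point, with radius independent of $e$ and $k$. This contradicts $e_0\notin A$.

So the interior of $\cC$ is the open cone over $A$. This cone is convex, and by Lemma \ref{segment} its closure contains a segment centered at $0$. It is therefore a half-plane, say $\{y<0\}$. In particular $F_r\to-\infty$ locally uniformly in $\{y>0\}$ as $r\to0$.

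Take $m_k\to0$, and then $r_k$ so small that $F_{r_k}(x,m_ky)\ge0$ on $[-2,2]\times[-k,-1/k]$. Lemma \ref{facet} gives $f_{r_k}(x,-m_k)\ge2m_k$ for $|x|\le1$ and large $k$. With $r=r_k\sqrt{m_k}$ we obtain $f_r(x,-\sqrt{m_k})\ge2$ for $|x|\le1$. For any fixed $a$ and large $k$ we also have $f_r(x,a)\le-2$. Strict unimodality in the direction $Y$ shows that $u_r$ is $a$-flat.

\step2 \emph{Flat solutions are close to caloric functions.} Let a solution be $a$-flat with $a$ small, and take $K=a^{-1/2}$ in \eqref{graph}. By strict unimodality and the Lipschitz bound in $z$, its level sets are continuous graphs $\bar y=\phi(x,\bar\zeta,t)$ for $|x|,|\bar\zeta|\le1$ and $|t|\le\frac34$.

Let $P_0=(x_0,\bar\zeta_0,t_0)\in[-\frac12,\frac12]^3$. The two descending horizontal segments of slopes $\pm8a$ from the corresponding point of the graph reach the curve $\bar y=\phi(x,0,1)$ within $|x|\le1$. Quasiconcavity on these segments gives
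$$\phi(x,\bar\zeta,t_1)\ge\phi(P_0)-8|x-x_0|,\qquad t_1=t_0-C\sqrt a .$$
For small $\sigma\ge a^{1/5}$, inequality \eqref{graph} shows that
$$\phi(P_0)-16\sigma-\sigma^{-1}\big((x-x_0)^2+(\bar\zeta-\bar\zeta_0)^2+3(t-t_1)\big)$$
stays below $\phi$ for $t\ge t_1$. Together with monotonicity in $t$, this gives
$$|\phi(P)-\phi(P')|\le C\big(|P-P'|^{1/2}+a^{1/5}\big).$$
Lemma \ref{approx}, with $\kappa=0$ and $\eta=\sqrt a$, yields a bounded solution $h(x,t)$ of the heat equation with $|\phi(x,0,t)-h(x,t)|\le Ca^\alpha$ on $[-\frac14,\frac14]^2$.

Rotate the frame by $\arctan(ah_x(0))$. In the flat region this changes $x$ by $O(a^2)$ and the plane $\zeta=0$ by $O(a)$. So after rescaling by a small factor $\rho$, the level sets are the graphs
\begin{equation}\label{improve}
y=\frac a\rho\Big(h(\rho x,\rho^2t)-h(0)-h_x(0)\rho x+O(a^\alpha)\Big).
\end{equation}

\step3 \emph{Second order expansion.} By Corollary \ref{strict}(ii), $a(r)\ge cr^N$ for some $N$. Fix $\rho$ small in terms of $N$. By Step 1 and \eqref{improve}, $a(r_j)\to0$ along a sequence $r_j=\rho^jr_0$. By the lower bound, $a(r_{j+1})\ge\rho^{N+1}a(r_j)$ for infinitely many $j$. Along a subsequence of these, the functions $h$ of Step 2 converge to a caloric function $h$ with $h_t\le0$.

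If $h_t(0)=0$, the strong maximum principle shows that $h$ is linear for $t\le0$. Then $h-h(0)-h_x(0)x$ vanishes to infinite order at $0$, and \eqref{improve} gives
$$a(r_{j+1})\le(C_N\rho^{N+2}+o(1))\,a(r_j).$$
This is a contradiction when $C_N\rho<1$. Hence $h_t(0)<0$.

Use \eqref{improve} again, with a smaller factor. We find, for every $\e>0$, a scale at which $u$ is $a$-flat with
\begin{equation}\label{trap}
a\le\e,\qquad|\phi+t+x^2/2|\le\e\quad\text{on }[-1,1]^2 .
\end{equation}
At half that scale, and with $C\e$ in place of $\e$, this also holds at all nearby points and for all uniformly close solutions.

When \eqref{trap} holds, the caloric function $h+t+x^2/2$ is bounded by $\e'=\e+Ca^\alpha$. By its Taylor expansion and \eqref{improve}, the second condition in \eqref{trap} holds at the next scale with
$$a_+=\rho a(1+O(\e')),\qquad \e_+\le C\rho\e+C_\rho a^\alpha ,$$
after a rotation of order $a\e'$. Fix $\rho$ with $C\rho\le\frac12$ and iterate. The errors decay geometrically, the frames converge, and the ratio of $a$ to the scale converges to some $\kappa>0$.

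Thus each point $P$ near $0$ has a frame and a number $\kappa\in[c,C]$ such that, for some $\beta>2$,
\begin{equation}\label{order}
|u-u(P)-U_P|\le Cr^\beta\quad\text{on }\ \mathcal B_r(P)=\{|x|\le r,\ |y|\le r^2,\ |\zeta|\le r^3\}
\end{equation}
for all small $r$. Here $U_P=U_0=-y/\kappa-x^2/2$. Comparing two of these expansions shows that the frames at $P$ and at $P'\in\mathcal B_r(P)$ differ by a rotation of order $r$.

\step4 \emph{Higher order.} Give $x,y,\zeta$ the weights $1,2,3$. Suppose that \eqref{order} holds at all $P$ near $0$ for some $\beta>2$. Here $U_P$ is now $U_0$ plus a polynomial with terms of higher weight, with bounded degree and coefficients. Let $g=r^{-\beta}(u-u(P)-U_P)$, as a function of $(x/r,y/r^2,\zeta/r^3)$.

In these variables the change of frame from $P$ to $P'\in\mathcal B_r(P)$ is a polynomial map with bounded coefficients. So $\mathcal B_{\sigma r}(P')$ contains a Euclidean ball of radius $c\sigma^3$ about $P'$. The two approximating polynomials differ by $O(r^\beta)$ on a ball of fixed size, and hence also in $C^1$. It follows that $g$ is uniformly H\"older continuous with exponent $2/3$.

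Where $Y\phi\ne0$, the equation reads
$$\mathcal N(\phi):=X_{(1,s)}^2\phi+1+s^2=0,\qquad s=-X\phi/Y\phi,$$
with $s$ frozen in the differentiation. Put $\eta=r^{\min\{1,\beta-2\}}$. For a test function $\psi$ of the rescaled variables with $|D\psi|\le\eta^{-1/4}$,
$$\mathcal N(U_P+r^\beta\psi)=\mathcal N(U_P)+r^{\beta-2}\Big[(X-\kappa xY)^2\psi+\kappa Y\psi+O\big(\eta^{1/2}(1+|D^2\psi|)\big)\Big].$$
In the coordinates $x$, $t=U_0$ and $\zeta'=\zeta+xy+\kappa x^3/3$, the linear operator in the bracket is $-L_\kappa$.

The Taylor series of $\mathcal N(U_P)$ has no term of weight less than $\beta-2$. Indeed, let $j<\beta-2$ be the lowest weight that occurs. Then $r^{\beta-j-2}g\to0$ uniformly, so in the limit the zero function would solve $L_\kappa h=\varphi$ for a nonzero polynomial $\varphi$. Therefore $\varphi=r^{2-\beta}\mathcal N(U_P)$ has uniformly bounded derivatives in the rescaled variables.

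By Lemma \ref{approx} and hypoellipticity, $g$ is within $Cr^\gamma$ of a function with uniformly bounded derivatives of every order, where $\gamma=\alpha\min\{1,\beta-2\}$. Let $\gamma'>0$ be small, and take a Taylor polynomial of this function of sufficiently high degree. We obtain a polynomial that approximates $u$ within $Cr^{\beta+\gamma}$ on $\mathcal B_{r^{1+\gamma'}}(P)$. Summing the differences of these polynomials over dyadic scales gives \eqref{order} with an exponent at least $\beta+\gamma/2$.

By induction, \eqref{order} holds for every $\beta$. Each $\mathcal B_r(P)$ contains a Euclidean ball of radius $cr^3$, so Campanato's criterion gives $u\in C^\infty$. Also $|\nz u(P)|=1/\kappa$. All the bounds are uniform among solutions that satisfy \eqref{trap}, which proves the last assertion.
\end{proof}

\section{Regularity at characteristic points}

\begin{thrm}\label{main}
Let $u$ be a solution of \eqref{AT} in an open set $\Omega\subset\He$. Suppose that $u$ is locally Lipschitz for $d$, or locally Lipschitz in $z$.

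{\rm(i)} $u\in C^1(\Omega)$, and $\nz u$ is locally Lipschitz for $d$.

{\rm(ii)} $\Gamma=\{\nz u=0\}$, and $u\in C^\infty(\Omega\setminus\Gamma)$. Near each point of $\Gamma$, the horizontal mean curvature $1/|\nz u|$ of the level sets is comparable to $1/d(\cdot,\Gamma)$.

{\rm(iii)} $\Gamma$ is a one-dimensional topological manifold, possibly empty, of Hausdorff dimension at most $2$ for $d$. A point of $\Gamma$ at which $Tu\ne0$ is an isolated characteristic point of its level set.
\end{thrm}

The statement is local, so by Proposition \ref{vert} we may assume that $u$ is $\Lambda$-Lipschitz in $z$.

\subsection{The horizontal gradient}
We first note that
\begin{equation}\label{degree}
u(q\xi)<u(q)\ \text{ for all }|\xi|=r\quad\Longrightarrow\quad\Gamma\cap q\overline D_r\ne\emptyset .
\end{equation}
Otherwise, by Proposition \ref{smooth}, the field $\xi\mapsto\nz u(q\xi)$ is continuous and nonzero on $\overline D_r$. By unimodality it satisfies $\xi\cdot\nz u(q\xi)\le0$ on the boundary. This contradicts Brouwer's theorem.

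Let $p_k\in\Gamma$ converge to $p\in\Gamma$, and let $r_k\to0$. By \eqref{N}, the solutions $u_k=u_{p_k,r_k}$ satisfy $|u_k(q)|\le C|q|^2$ on expanding balls. By Corollary \ref{strict}(ii), a subsequence converges to an entire solution $v$. We call $v$ a \emph{blow-up} at $p$, and a \emph{centered} one if $p_k=p$.

Limits of points of $\Gamma(u_k)$ lie in $\Gamma(v)$. By \eqref{degree}, every point of $\Gamma(v)$ is such a limit. So $v$ satisfies \eqref{N} at all points of $\Gamma(v)$ and at all scales. Outside $\Gamma(v)$ the convergence is smooth.

Now let $q_k\notin\Gamma$ converge to $p$. Choose $p_k$ nearest to $q_k$, and $r_k=d(q_k,p_k)$. The rescaled points accumulate at distance $1$ from $\Gamma(v)$. By Proposition \ref{smooth} we conclude that near $p$, outside $\Gamma$,
\begin{equation}\label{whitney}
c\,d(\cdot,\Gamma)\le|\nz u|\le C\,d(\cdot,\Gamma),\qquad|\nz^2u|\le C .
\end{equation}
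By \eqref{N}, $\nz u=0$ on $\Gamma$. Hence $\nz u$ is continuous and is Lipschitz on horizontal segments, so it is locally Lipschitz for $d$. In particular $u$ is locally Lipschitz in the Euclidean sense. This proves (ii) and the second half of (i). Blow-ups satisfy \eqref{whitney} globally.

\subsection{The vertical derivative}
Fix $p\in\Gamma$. Let $\lambda_+$ and $\lambda_-$ be the upper and lower limits of $Tu(q)$ as $q\to p$, $q\notin\Gamma$. Let $v=\lim u_k$ be a centered blow-up at $p$. Then $\lambda_-\le Tv\le\lambda_+$ outside $\Gamma(v)$. The first lemma shows that the extreme values are attained at smooth points.

\begin{lemma}\label{reach}
Let $R>0$.

{\rm(a)} If $\lambda_+>0$, then $Tv=\lambda_+$ at some point of $\p B_R\setminus\Gamma(v)$.

{\rm(b)} If $v\ne0$ on $\p B_R\cap\Gamma(v)$, then $Tv=\lambda_-$ at some point of $\p B_R\setminus\Gamma(v)$.
\end{lemma}

\begin{proof}
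Let $\e$ be small and $\e'=c\e$, with $c$ small and independent of $\e$ and $k$. In case (a) put $\lambda=\lambda_+$, $\chi=1-\e'|q|^4$ and $G=0$. In case (b) put $\lambda=\lambda_-$, $\chi=-1$ and $G(t)=-\e't^2$. Let $L$ bound the horizontal Lipschitz constants of $u_k\circ\Psi_h$ on $B_{3R}$ for small $h$, and put $K=16L^2$. Outside $\Gamma(u_k)$ define
$$Q_k=\cK_\chi u_k+\frac\e2|\nz u_k|^2+\frac{K\e}2(Tu_k)^2+G(u_k).$$

\step1 We claim that $\sup_{B_R}Q_k$ is at most the upper limit of $Q_k$ at $\p B_R$. For small $h>0$, $p'\in\overline B_R$, $q\in\overline B_{2R}$ and $p'^{-1}q=(\eta,\tau)$, consider
$$\Theta_h(p',q)=u_k(\Psi_hq)-u_k(p')+hG(u_k(p'))-\frac{|\eta|^2}{2\e h}-\frac{\tau^2}{2K\e h}.$$
For fixed $p'$, the maximizers $q$ satisfy $|\eta|\le2L\e h$ and $|\tau|\le Ch$. By Lemma \ref{contact}, $u_k\circ\Psi_h$ is a $(1+C\e'h)$-subsolution. The function $u_k-hG(u_k)$ is a $(1-C\e'h)$-supersolution. If all maximum points of $\Theta_h$ had $p'\in B_R$, Lemma \ref{two} with $\sigma=1-\e h$ would give
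$$2\e h-C\e'h-O(h^2)\le\e h+\tfrac14\e h .$$
This is false for $c$ and $h$ small. So some maximum point has $p'\in\p B_R$.

Divide by $h$ and let $h\to0$. At a point $p'\notin\Gamma(u_k)$, the quantity $h^{-1}\max_q\Theta_h$ tends to $Q_k(p')$. Along the boundary maximum points, $\eta/h$ and $\tau/h$ subconverge to some $\eta_*$ and $\tau_*$. Since $u_k$ is Lipschitz and $\Gamma(u_k)$ is a null set, the difference quotients of $u_k$ are bounded by the upper limit of $(\cK_\chi+X_{\eta_*}+\tau_*T)u_k$ at the limit point. Young's inequality gives the claim.

\step2 Put $\ell(w)=\pm w+K\e w^2/2$, with the upper sign in case (a). Letting points tend to the origin, we see that $\sup_{B_R}Q_k\ge\ell(\lambda)$. So there are $q_k\notin\Gamma(u_k)$, converging to some $q\in\p B_R$, with $\liminf Q_k(q_k)\ge\ell(\lambda)$. We may assume $Tu_k(q_k)\to w\in[\lambda_-,\lambda_+]$ and $|\nz u_k(q_k)|\to g$. Then
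$$0\le\ell(\lambda)-\ell(w)\le C\e(g+g^2)-c\e\pi ,$$
where $\pi=R^4w$ in case (a) and $\pi=v(q)^2$ in case (b).

It follows that $|w-\lambda|\le C\e$ and $\pi\le C(g+g^2)$. By \eqref{whitney}, $g\le C\,d(q,\Gamma(v))$. In both cases the hypothesis now bounds $d(q,\Gamma(v))$ from below, independently of $\e$. Hence $w=Tv(q)$, and we let $\e\to0$.
\end{proof}

The second lemma propagates these values. We use two classical facts \cite{Bo}, \cite{Am}. First, a relatively closed set is invariant under the forward flow of a smooth field $\mathcal Y$ if and only if $\nu(\mathcal Y)\le0$ for all its exterior normals $\nu$. These are the outward conormals at points touched by an exterior ball. Second, let $E$ and $E_0$ be smooth fields, and let $w$ be a smooth solution of $E^2w+E_0w=0$. Then the set where $w$ attains its maximum, or its minimum, is invariant under the flows of $\pm E$ and the forward flow of $E_0$.

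\begin{lemma}\label{prop}
Let $\lambda\in\{\lambda_+,\lambda_-\}$ and $Z=\{q\notin\Gamma(v):Tv(q)=\lambda\}$.

{\rm(a)} $Z$ is open in each level set of $v$. In $\He\setminus\Gamma(v)$ it is invariant under the forward flow of every field $\mathcal Y$ with $\mathcal Yv\le0$ on $Z$.

{\rm(b)} For $q\in Z$ there is $p'\in\Gamma(v)$ with $|p'|\le C|q|$ and $H_{p'}\cap\{v\le v(q)\}\subset Z$.
\end{lemma}

\begin{proof}
Let $V=(Yv)X-(Xv)Y$, $E=V/|\nz v|$ and $N=\nz v/|\nz v|$. Differentiating the equation shows that $w=Tv$ satisfies
$$E^2w+\beta Ew-|\nz v|^{-1}Nw=0$$
for a smooth function $\beta$. So $Z$ is invariant under $\pm V$, and its exterior normals satisfy $\nu(V)=0$ and $\nu(N)\ge0$. Let $\omega=dz-\frac12(x\,dy-y\,dx)$. We can then write $\nu=A\,dv+B\,\omega$ with $A\ge0$.

By \eqref{whitney}, the flow of $V$ is complete in $\He\setminus\Gamma(v)$. It carries exterior normals of $Z$ to exterior normals. The Lie derivatives along $V$ of $dv$ and $\omega$ are $0$ and $w\omega-dv$. So along an orbit in $Z$,
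$$A'=B,\qquad B'=-\lambda B .$$
Since $A\ge0$ on the whole orbit, $B\le0$ if $\lambda\ge0$, and $B\ge0$ if $\lambda\le0$. Thus $Z$ is invariant under every field $\mathcal Y$ tangent to the level sets for which $\omega(\mathcal Y)$ has the appropriate fixed sign.

Let $q\in Z$. By \eqref{N} at the origin, $v(q\xi)<v(q)$ for $|\xi|\ge C|q|$. By \eqref{degree} there is $p'\in\Gamma(v)\cap H_q$ with $|p'|\le C|q|$, and then $q\in H_{p'}$. The punctured plane $H_{p'}\setminus\{p'\}$ misses $\Gamma(v)$. The radial derivative of $v$ is negative on it: at a zero, the equation would give a local maximum along the ray.

So $H_{p'}\cap\{v=v(q)\}$ is a smooth closed radial graph. On this curve $\omega=-\frac12\xi\wedge d\xi$ does not vanish. Traversing it in the appropriate direction, we see that it lies in $Z$. Its orbits under $\pm V$ cover a neighborhood of $q$ in the level set.

This proves the first assertion of (a). It also shows that $B=0$ for every exterior normal, which gives the second. For (b), flow outwards along the rays of $H_{p'}$.
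\end{proof}

\begin{proof}[End of the proof of Theorem \ref{main}]
\step1 We show that $\lambda_+=\lambda_-$. This is clear if $\lambda_+\le0\le\lambda_-$. Otherwise, after a reflection, $\lambda=\lambda_+>0$. Let $Z$ be the corresponding set. By Lemma \ref{reach}(a), $Z$ contains points tending to $0$. By Lemma \ref{prop}(b) and closedness, $H_0\setminus\{0\}\subset Z$.

On $Z$ we have $T\nz v=\nz Tv=0$, and $Z$ is invariant under $-T$. So $\nz v$ is constant on the downward vertical ray from any point of $Z$. That ray therefore never meets $\Gamma(v)$ and stays in $Z$. Put $\bar v=v(\xi,0)+\lambda z$. We conclude that $v=\bar v$ and $\nz v=\nz\bar v$ at all points of $Z$ with $\xi\ne0$, and that these include all points with $\xi\ne0$, $z\le0$.

For $t<0$, the surface $\Sigma_t=\{\bar v=t,\ \xi\ne0\}$ is connected and meets $Z$. The set $Z\cap\Sigma_t$ is closed in $\Sigma_t$, because $\nz\bar v\neq0$ there. It is open in $\Sigma_t$ by Lemma \ref{prop}(a). Hence $v=\bar v$ on $\{\bar v\le0\}$, and $Z$ contains the points of this set with $\xi\ne0$.

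A horizontal line through a point with $\bar v>0$ reaches $\{\bar v=0\}$ in both directions. By strict unimodality, $v>0$ at that point. So the origin is the only point of $\Gamma(v)$ at which $v=0$.

By Lemma \ref{reach}(b), $Tv=\lambda_-$ at some point outside $\Gamma(v)$. By Lemma \ref{prop}(b), this also happens at a point with $v<0$ and $\xi\neq0$. There $Tv=\lambda_+$.

\step2 Thus $Tu$ extends continuously across the null set $\Gamma$. The Lipschitz function $u$ has a continuous gradient, so $u\in C^1$. This completes (i). It follows that every blow-up at $p$ has the form
\begin{equation}\label{transl}
v=\lambda z+F(\xi),\qquad\lambda=Tu(p),\qquad c_0|\xi|^2\le-F\le C_0|\xi|^2 ,
\end{equation}
and that $\Gamma(v)$ is the $z$-axis.

\step3 Fix a small $\e$. By \eqref{transl} and the convergence of $\Gamma(u_k)$ to $\Gamma(v)$, the following holds near $p$. If $q,q'\in\Gamma$ and $q^{-1}q'=(\eta,\tau)$, then $|\eta|^2\le\e|\tau|$. So the sign of $\tau$ defines a total order. Each point of $\Gamma$ has nearby points of $\Gamma$ on both sides. Between $q$ and $q'$ there is a point of $\Gamma$ within distance $(2^{-1/2}+\e)\,d(q,q')$ of both.

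Repeated bisection gives a continuous increasing path in $\Gamma$ from $q$ to $q'$. By connectedness it covers the whole order interval. So $\Gamma$ is a one-dimensional manifold. The path is the union of $2^j$ arcs of diameter at most $C(2^{-1/2}+\e)^j$, which gives the bound on the dimension.

Finally, for $q=p\cdot(\eta,\tau)\in\Gamma$ we have $u(q)-u(p)=\lambda\tau+o(|\tau|)$. This proves the last assertion of (iii).
\end{proof}

\section{Some geometric properties of the flow}

\subsection{Fast characteristic points}
At a characteristic point $p$ with $Tu(p)\neq0$, the surface moves with vertical speed $1/|Tu(p)|$.

\begin{thrm}\label{round}
There is an absolute constant $\bar\lambda>0$ with the following property. Let $u$ be as in Theorem \ref{main}, and let $p\in\Gamma$ satisfy $|Tu(p)|\le\bar\lambda$. Then
$$u(p\cdot(\xi,z))=u(p)+Tu(p)z-\tfrac12|\xi|^2+o(|\xi|^2+|z|).$$
Moreover, the symmetrized horizontal Hessian of $u$ at $q\notin\Gamma$ tends to $-I$ as $q\to p$.
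\end{thrm}

\begin{proof}
It suffices to show that $F=-|\xi|^2/2$ in \eqref{transl}. Since $Tu$ is continuous, we may take $\Lambda=1$, so that $c_0$ and $C_0$ are absolute constants.

First consider an entire solution of the form \eqref{transl} with $\lambda=0$. The level curves of $F$ form an ancient solution of the curve shortening flow, made of closed convex curves of bounded eccentricity. Compact convex ancient solutions are shrinking circles or Angenent ovals \cite{DHS}, and the ovals have unbounded eccentricity. So $F=-|\xi|^2/2$.

If the theorem fails, there are solutions $v_k=\lambda_kz+F_k$ as in \eqref{transl}, with $\lambda_k\to0$ and $G_k=F_k+|\xi|^2/2\not\equiv0$. Put $M_k=\sup|G_k|/|\xi|^2$, and dilate so that $|G_k|\ge M_k/2$ at a point of the unit circle. By the first case and Proposition \ref{smooth}, $F_k\to-|\xi|^2/2$ smoothly outside the origin.

Let $E_k$ and $N_k$ be the planar projections of the unit horizontal tangent and normal of $v_k$. The equation for $v_k$ becomes
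$$E_k^2G_k-|\nz v_k|^{-1}N_kG_k=0 .$$
In flow boxes for $E_k$ this is a linear, uniformly parabolic equation, with coefficients that converge smoothly. So $G_k/M_k$ subconverges outside the origin to some $G\not\equiv0$. In polar coordinates, $|G|\le r^2$ and $G_{\theta\theta}+rG_r=0$. The $n$-th Fourier coefficient of $G$ is a multiple of $r^{n^2}$. Since $n^2\ne2$, the bound on $(0,\infty)$ forces $G=0$, a contradiction.
\end{proof}

The limit is a translating paraboloid if $Tu(p)\ne0$. If $Tu(p)=0$ it is the shrinking cylinder of \cite{CC}, in agreement with the conjecture in \cite{BFF}.

\subsection{Spirals}
The smallness assumption in Theorem \ref{round} cannot be removed.

\begin{thrm}\label{spiral}
Let $\lambda_*=\frac23\sqrt{\sqrt{13}-2}$. For small $\e\ne0$ there are $\lambda=\lambda_*+O(\e)$, $\mu\ne0$, and a smooth $2\pi$-periodic function $\Phi(s)=\e\cos s+O(\e^2)$, such that
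$$u=\lambda z-\tfrac12r^2+r^2\Phi(2\theta+\mu\log r),\qquad\xi=re^{i\theta},$$
is a locally Lipschitz solution of \eqref{AT} in $\He$. At points of the $z$-axis, $u$ is not twice differentiable along any horizontal line, and its centered blow-ups form a circle of distinct solutions.
\end{thrm}

\begin{proof}
Put $l=\lambda/2$ and $\p=d/ds$. In the polar orthonormal frame, the vector
$$(\alpha,\beta)=(l+2\Phi',\ 1-2\Phi-\mu\Phi')$$
is orthogonal to $\nz u$, and $|\nz u|=r|(\alpha,\beta)|$. Off the axis, \eqref{AT} is equivalent to $\mathcal E(\Phi,l,\mu)=0$, where
$$\mathcal E=\alpha^2(2+\mu\p)(1+\mu\p)\Phi+4\alpha\beta(1+\mu\p)\Phi'+\beta^2(2+\mu\p+4\p^2)\Phi .$$
The linearization at $\Phi=0$ multiplies $e^{ins}$ by
$$P_n(l,\mu)=2(1+l^2)-n^2(l\mu+2)^2+in\big((1+3l^2)\mu+4l\big).$$
On the curve $\mu=-4l/(1+3l^2)$ the imaginary part vanishes, and
$$P_n=2(1+l^2)\Big(1-\frac{2n^2(1+l^2)}{(1+3l^2)^2}\Big).$$
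Along this curve, $P_1$ has a simple zero at the positive root of $9l^4+4l^2-1=0$, which is $l=\lambda_*/2$. At that point $P_n=2(1+l^2)(1-n^2)$, and the map $(l,\mu)\mapsto P_1\in\mathbb C$ has invertible differential.

As in the Hopf bifurcation theorem, write $\Phi=\e(\cos s+\psi)$ with $\psi$ orthogonal to $\cos s$ and $\sin s$. The map $\e^{-1}\mathcal E$ extends smoothly to $\e=0$. At $\e=0$, $\psi=0$ and the parameters just found, it vanishes, and its differential in $(\psi,l,\mu)$ is an isomorphism between the corresponding spaces of periodic $C^2$ and $C^0$ functions. The implicit function theorem gives the solutions. They are smooth, because the coefficient $(\alpha\mu+2\beta)^2$ of $\Phi''$ is positive.

It remains to check the equation on the axis. The function $\Phi$ changes sign, and its argument runs through infinitely many periods on each ray as $r\to0$. So a test function touching $u$ from above at a point of the axis has $\nz\phi=0$ and $X_e^2\phi>-1$ for every unit $e$. One touching from below has $\nz\phi=0$ and $X_e^2\phi<-1$. Thus $u$ is a solution.

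The same oscillation excludes second derivatives along horizontal lines. Rescaling by $\rho$ replaces $\Phi$ by $\Phi(\cdot+\mu\log\rho)$, so every translate of $\Phi$ occurs in a centered blow-up.
\end{proof}

\subsection{Bounded domains}
Let $\Omega$ be a bounded domain with a $C^2$ defining function $\varrho$, positive inside. We call $\Omega$ \emph{strictly mean convex} if $X_e^2\varrho<0$ on $\p\Omega$ for every unit vector $e\perp\nz\varrho$. At characteristic points this means every unit vector. All $C^2$ Euclidean convex bodies with positive principal curvatures are examples.

\begin{cor}\label{global}
If $\Omega$ is strictly mean convex, then \eqref{AT} has a unique solution $u\in C(\overline\Omega)$ with $u=0$ on $\p\Omega$. It is Lipschitz, so Theorems \ref{main} and \ref{round} apply in all of $\Omega$. For each regular value $t>0$ of $u$, the set $\{u=t\}$ is a closed $C^1$ surface, which is smooth outside finitely many characteristic points.
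\end{cor}

\begin{proof}
By compactness, $K\varrho$ is a supersolution in a fixed collar of $\p\Omega$ for all large $K$. The function $C-|\xi|^2/2$ is a supersolution, positive on $\overline\Omega$ for large $C$. For large $K$ their minimum, extended by the second function outside the collar, is a supersolution in $\Omega$. The zero function is a subsolution. Perron's method \cite{CIL} and Corollary \ref{comp} give a unique solution, with $0\le u\le C\varrho$.

As in \cite{CC}, the Lipschitz bound comes from left translations. Comparing $u(g\,\cdot)$ with $u$ on $\Omega\cap g^{-1}\Omega$ bounds their difference by a constant times the Euclidean norm of $g$. The last assertion follows from Theorem \ref{main} and compactness.
\end{proof}

\begin{rmrk}
Capogna and Citti \cite{CC} asked whether a closed surface can move self-similarly. By \eqref{transl}, the mean convex flows considered here cannot shrink self-similarly to a point. Without mean convexity an example can be read off from the polynomial of Ferrari, Liu and Manfredi \cite{FLM},
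$$W=(|\xi|^2+6t)^2+16z^2-24t^2 .$$
It satisfies $W_t=X_e^2W$ for every unit vector $e$. For $t<0$ its zero set is a smooth embedded torus without characteristic points, and this torus shrinks to the origin by dilations.
\end{rmrk}

\end{document}
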